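# Graceful labelings of large trees with many internal vertices

Claude

*Autonomous unpublished manuscript*

**Abstract.** The graceful tree conjecture states that the vertices of every tree with $n$ edges can be labeled $0,\dots,n$ so that the edge lengths are $1,\dots,n$. For every fixed $\delta>0$ we prove it for all sufficiently large trees with at most $(1-\delta)n$ leaves, with no restriction on the degrees. We also prove it for all sufficiently large spiders. Trees that consist mostly of long paths are labeled by a sweep from the extreme labels to the middle. Trees in which many vertices carry leaves are labeled by a random construction followed by absorption. Both arguments rest on one lemma about zero-sum triples of integers. The full conjecture is not proved here: Some trees in which almost all vertices are leaves remain open.

## 1. Introduction

### 1.1 The problem

A *graceful labeling* of a tree with $n$ edges uses each of the labels $0,\dots,n$ once and gives the edges the lengths $1,\dots,n$. Here an edge with ends labeled $i$ and $j$ has *length* $|i-j|$. Li [12] recently showed that trees with $n$ edges have $n!\,(2/\pi)^ne^{O(\log^4n)}$ graceful labelings in total. This far exceeds the number of trees up to isomorphism, but it does not say which trees occur. The graceful tree conjecture of Ringel, Kotzig and Rosa [16] says that all of them do.

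The published exact results concern special families, such as caterpillars [16], trees with at most four leaves [6], trees of diameter at most five [5], and certain spiders [2, 17]; see [4]. For general trees, relaxations are known. Adamaszek, Allen, Grosu and Hladký [1] label trees of maximum degree $o(n/\log n)$ using $(1+o(1))n$ labels. Letzter, Pokrovskiy and Williams [11] obtain $(1-o(1))n$ distinct lengths for every tree. Ringel's conjecture, a consequence of the graceful tree conjecture, holds for large $n$ [9, 13]. Müyesser and Pokrovskiy [15] proved the modular analog for large trees of bounded degree.

### 1.2 Results

A vertex is *internal* if it is not a leaf, and it is a *support* if it is adjacent to a leaf. Throughout, the tree $T$ has $n\ge2$ edges, $m$ internal vertices, $k$ supports and $\ell$ leaves.

**Theorem 1.1 (Few supports).** *There is a constant $\delta_0>0$ such that every tree with $k\le\delta_0m$ is graceful.*

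**Theorem 1.2 (Many supports).** *For every $\delta>0$, every sufficiently large tree with $k\ge\delta n$ is graceful.*

**Theorem 1.3 (Main theorem).** *For every $\delta>0$, every sufficiently large tree with at most $(1-\delta)n$ leaves is graceful.*

*Proof of Theorem 1.3 from Theorems 1.1 and 1.2.* We have $m\ge\delta n$, so either $k\le\delta_0m$ or $k\ge\delta_0\delta n$. ∎

A *spider* is a tree with at most one vertex of degree greater than two.

**Corollary 1.4.** *Every sufficiently large spider is graceful.*

### 1.3 Approach

In the rainbow maps of [12], each vertex chooses an edge and the shape of the tree is left free. When the shape is prescribed, we must match three kinds of objects: the label $p$ of a parent, the label $x$ of its child, and the signed length $x-p$. The triple $(p,-x,x-p)$ has sum zero. We show that a random family of such triples, taken from three lines, can absorb any small leftover whose sum is zero.

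Several ideas come from earlier work. Placing adjacent vertices at opposite labels is the basis of [1], and placing vertices of high degree near label $0$ is used in [11]. An algebraic template modified by small trades is Keevash's idea [8]. Absorbing zero-sum sets, and rerouting paths after an exact matching, follow Müyesser and Pokrovskiy [14]. The division into trees with many leaves and trees with long paths is standard [10].

*Outline.* Sections 2 and 3 contain the tools. Section 4 completes a labeling in which only long paths are missing, and Section 5 deduces Theorem 1.1. Section 6 proves Theorem 1.2 and Corollary 1.4.

*Notation.* We write $x_+=\max(x,0)$. The letters $C$ and $c$ often denote large and small positive constants. We prove Theorems 1.1 and 1.2 by considering a sequence of counterexamples and passing to subsequences freely. "Whp" means with probability tending to $1$.

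## 2. Greedy labels and random matchings

A *partial labeling* gives distinct labels in $\{0,\dots,n\}$ to some vertices, so that the edges with two labeled ends have distinct lengths. The other labels and lengths are *free*.

Root $T$ at an internal vertex. A set is *closed* if it contains the last common ancestor of any two of its members. The closure of $t$ vertices has fewer than $2t$ vertices. If $S$ is closed, a vertex outside $S$ has at most one child in $S$, and each component of $T-S$ has at most two neighbors in $S$.

To label vertices *greedily* is to label them one at a time, ancestors first. If $u$ labels and lengths are in use, a vertex with $t$ labeled neighbors has at most $(2t+1)u+t^2$ forbidden labels.

**Lemma 2.1 (Small labels).** *Let $v_1,\dots,v_t$ be vertices and let $a\in\{0,2\}$. Their closure has a partial labeling with labels $\equiv a\pmod{10}$ and at most $Ct$, in which $v_1$ gets $a$ and, for each $i\le t$, at least $i$ of the $v_j$ have labels at most $Ci$.*

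*Proof.* In stage $j$, label greedily the new vertices in the closure of $v_1,\dots,v_{2^j}$. Each has at most two labeled neighbors, so its smallest admissible label is $O(2^j)$. ∎

A *fractional matching* gives nonnegative weights to the edges of a hypergraph so that the *load*, the total weight through a vertex, is at most $1$.

**Fact 2.2 (Kahn [7, Theorem 1.2]).** *For all $K$ and $\varepsilon>0$ there is $\alpha>0$ with the following property. Suppose that a hypergraph with edges of size at most $K$ has a fractional matching of total weight $t$, with weight less than $\alpha$ through each pair of vertices. Then it has a matching with at least $(1-\varepsilon)t$ edges.*

Let each of $O(N)$ elements receive a random *role* from a bounded list. Assume that there is a graph of bounded degree on the elements such that the roles of two sets are independent whenever the sets are disjoint and no edge joins them. A *site* $v$ is an element together with a role, and $\pi(v)$ is the probability that it occurs. A *pattern* is a bounded set of sites on distinct elements, each with $\pi(v)$ bounded away from $0$.

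**Lemma 2.3 (Random roles).** *Weight the patterns so that each site has load $w(v)\le\pi(v)$ and the weight through any two elements is $o(1)$. Fix a bounded number of sets $U$ of sites. Whp there are disjoint patterns, all of whose sites occur, that leave at most $\sum_{v\in U}(\pi(v)-w(v))+o(N)$ occurring sites of each $U$ uncovered.*

*Proof.* Delete the patterns containing two adjacent elements; their total weight is $o(N)$. If all sites of a pattern $e$ occur, give it the new weight $w(e)/\prod_{v\in e}\pi(v)$. Given that $v$ occurs, its new load has mean $w(v)/\pi(v)$. The variance is $o(1)$ by the condition on pairs. The loads are bounded, so after deleting the patterns at $o(N)$ sites and scaling by $1-o(1)$, we have a fractional matching on the occurring sites. Its total deficit on $U$ is $d_U=\sum_{v\in U}(\pi(v)-w(v))+o(N)$.

We may assume that the sets $U$ partition the sites. If $d_U\ge\sqrt N$, add $\lceil d_U\rceil$ new vertices and spread the deficit of each site of $U$ evenly over two-element edges to them. Pad all edges to a common size with further new vertices, again evenly. The hypergraph is now uniform with total deficit $o(N)$, so Fact 2.2 gives a matching that misses $o(N)$ vertices. The added edges cover at most $d_U+1$ sites of $U$. ∎

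## 3. Zero-sum triples

Take three disjoint copies of $\mathbb Z$, whose elements we call *entries*. A *triple* has one entry in each coordinate and has sum zero. The *spoke* $\sigma_i(z)$ has $-z$ in coordinate $i$ and $\lfloor z/2\rfloor,\lceil z/2\rceil$ in the next two coordinates, taken cyclically. Whenever $a+b+c=0$, the two families
$$\{(a,-2a,a),\ (b,b,-2b),\ (-2c,c,c)\},\qquad\{(a,b,c),\ (b,c,a),\ (-2c,-2a,-2b)\}\tag{1}$$
have the same entries. The first family consists of spokes.

Two spokes *clash* if an entry of one has the same absolute value as an entry of the other. A *template* of radius $r$ and density $\rho$ is a random family of disjoint spokes $\sigma_i(z)$ with $|z|\le2r$, in which any spokes that do not clash are present independently, each with probability $\rho$. A bounded number of spokes may be excluded altogether.

### 3.1 Absorption

**Lemma 3.1 (Absorption).** *For each $\rho>0$ there is $\kappa>0$ such that whp a template has the following property. Let $\mathcal M$ consist of all but at most $\kappa r$ of its spokes. Let $W$ be a set of at most $\kappa r$ nonzero entries outside $\mathcal M$, of absolute value at most $3r$, with equally many in each coordinate and with total sum zero. Then $W$ and the entries of $\mathcal M$ can be partitioned into triples.*

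*Proof.* To *dissolve* a spoke is to move its entries from $\mathcal M$ to $W$. To *discard* a triple contained in $W$ is to move it to the partition. Both operations keep $W$ balanced and keep its sum zero. By (1), we can *release* a triple $(a,b,c)$ into $W$ by dissolving three spokes and discarding two triples.

Each move below uses boundedly many spokes. They depend on integer parameters ranging over a box of side $\Theta(r)$. Up to rounding, their entries are nonconstant affine functions of the parameters, and they clash for only an $O(1/r)$ fraction of the parameters. So there are $\Omega(r)$ versions of the move with no clashes among them. By Chernoff's bound and a union bound over the polynomially many inputs, whp $\Omega(r)$ of these versions lie in the template. We make $O(\kappa r)$ moves, so for small $\kappa$ a version is always available.

*(a) Shrinking.* Suppose that $z\in W$ and $|z|>r/1000$. Choose $y+y'=-z$ with $y,y'$ within $r/10^4$ of $-z/2$. For the other two coordinates $i,i'$, dissolve $\sigma_i(-y)$ and $\sigma_{i'}(-y')$, and discard the triple formed by $z,y,y'$. The four new entries are nonzero and have absolute value at most $|z|/3$. After eight generations, all entries of $W$ have absolute value at most $r/1000$.

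*(b) Merging.* Let $x,y\in W$ lie in the first two coordinates. For parameters $u,v$, release
$$(x+u,\ v,\ -x-u-v)\quad\text{and}\quad(x+u+v-y,\ y-u,\ -x-v),$$
and discard $(x,v,-x-v)$ and $(x+u+v-y,\ y,\ -x-u-v)$. This replaces $x,y$ by $x+u,\ y-u$. The same works for any two coordinates.

Split $W$ into groups with one entry in each coordinate. Order the groups so that all partial sums have absolute value at most $3r/1000$. Release one small triple to serve as the first *current* group.

Let the current group be $(a,b,c)$, with sum $s$, and let the next group be $(a',b',c')$. Apply the replacement to the pairs $(a,b')$, $(b,c')$, $(c,a')$, with parameters $(u_i,v_i)$ satisfying $u_1+u_2+u_3=-s$ and $|u_1|,|u_2|,|v_i|\le r/1000$. The current group becomes a triple, and we discard it. The modified next group becomes current. Its entries have absolute value at most $6r/1000$, and its sum is the next partial sum.

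The 18 released entries have linear parts $\pm u_i$, $\pm v_i$, $\pm(u_i+v_i)$. Hence two of the spokes can clash identically only if one of the three pairs $(x,y)$ has $x=0$, $y=0$ or $x+y=0$. We avoid this when choosing the preceding move. The last current group has sum zero, and we discard it. ∎

### 3.2 Three intervals

**Lemma 3.2 (Three intervals).** *There is $\varepsilon_0>0$ such that the following holds for $s\ge1/\varepsilon_0$. Let $A,B,C$ be sets of integers of absolute value at most $(1+\varepsilon_0)s$, each missing at most $\varepsilon_0s$ integers of $[-s,s]$. If they have equal sizes and total sum zero, they can be partitioned into triples.*

*Proof.* First remove at most three triples to dispose of the entries $0$. Let $r=s/2$. Each entry lies in at most five spokes with $|z|\le s$. Let it pick one of five options at random, and select the spokes picked by all their entries. This is a template of density $\rho=1/125$.

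Give each spoke weight $1/9$. Give weight $8/9$ to each triple $(a,\ e-2a,\ a-e)$, where $e=\lfloor3s/2\rfloor$ and $s/2\le a\le3s/4$, and also to its negative and their cyclic shifts. The average load is $\frac59+\frac49=1$ for $|z|<s/2$, and $\frac19+\frac89=1$ for $s/2<|z|<s$.

Subtract $\rho$ from the weight of each spoke. Smooth all weights by adding a uniformly random vector $(u,u',-u-u')$ with $|u|,|u'|\le\sqrt s$. Away from the breakpoints, the load of an entry is now its probability of lying outside the template, up to $o(1)$. Delete the triples near the breakpoints and scale by $1-o(1)$. By Lemma 2.3, the template together with further disjoint triples covers all but $o(s)$ entries of three copies of $[-s,s]$.

Delete the triples and spokes containing an entry outside $A,B,C$. This leaves $O(\varepsilon_0s)$ uncovered entries with sum zero, and Lemma 3.1 applies. ∎

Let $\mathcal K$ be the set of permutations $\pi$ of the integers in $[-s,s]$ for which $a\mapsto a+\pi(a)$ is also such a permutation. It is closed under inverses. By Lemma 3.2, any $\varepsilon_0s$ disjoint triples in $[-s,s]^3$ extend to a member of $\mathcal K$.

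**Lemma 3.3 (Routing).** *There is an even constant $M$ such that, for large $s$, every even permutation of $[-s,s]$ is a product of $M$ members of $\mathcal K$.*

*Proof.* Let $t\le cs$, with $c$ small. Choose $t$ disjoint copies of (1), each with nine distinct entries, and complete them by Lemma 3.2. Using the first families or the second families gives two members of $\mathcal K$ whose quotient is a product of $t$ disjoint $3$-cycles.

Any $3t$ distinct points can be sent to any $3t$ distinct points by a product of three members of $\mathcal K$. To send $a$ to $a'$, greedily choose a route $a\to y\to y'\to a'$ with $|y|,|y'|\le s/2$, $ay\le0$ and $a'y'\le0$, and then extend each step by Lemma 3.2. By conjugation, every product of $t$ disjoint $3$-cycles is a product of eight members of $\mathcal K$.

Every permutation is a product of two involutions, and a product of two transpositions is a product of at most two $3$-cycles. So every even permutation is a product of at most six products of disjoint $3$-cycles. Split each into $O(1/c)$ parts, and pad with factors $\pi\pi^{-1}$. ∎

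## 4. Filling in long paths

### 4.1 The statement

Let $I$ be an interval of $N+1$ labels, shifted to $\{0,\dots,N\}$. A label $z\le N/2$ is on the *left* and has *position* $z$. A larger label is on the *right* and has position $N-z$. The *level* of a length $d$ is $N-d$, and the level of a label is twice its position. The length of an edge between the two sides has as its level the sum of the positions of the ends.

Consider a partial labeling in which all free labels lie in $I$ and all free lengths are at most $N$. Suppose that the unlabeled vertices are exactly the inner vertices of some disjoint paths, called *threads*, and that they have degree two in $T$. Each thread has at least 200 edges. Its ends, the *terminals*, have labels in $I$ whose positions differ by at most $1$. They are on the same side if and only if the thread has an even number of edges.

A *mark* is a used label in $I$ or a used length that is at most $N$. Its weight is $1$ for a length, $-\frac12$ for the label of a terminal, and $-1$ for any other label. Define the *slack*
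$$S(j)=\frac j2+\sum_{\text{marks}}\text{weight}\cdot(j-\text{level})_+ .$$
Let $J$ be the lowest level of a mark, and let $q(j)$ count the marks of level at most $j+10\sqrt{S(j)}$.

**Lemma 4.1 (Sweep).** *There is an absolute $\varepsilon>0$ such that $T$ is graceful if the following conditions hold.*

- **(S1)** *We have $\varepsilon^{-4}\le J\le0.8N$, and every used label in $I$ has level at most $0.9N$. Every used length is at least $N/20$ or at most $\sqrt{S(N)}/10$, and the number of lengths of the second kind is even.*
- **(S2)** *For $J\le j\le N$ we have $S(j)>0$ and $q(j)\le\varepsilon\sqrt{S(j)}$.*
- **(S3)** *For $J\le j\le N$, the threads whose terminals have level at most $j+\sqrt j$ have at least $1.2j$ edges in total, unless they are all the threads.*
- **(S4)** *Some leaf, whose edge joins the two sides, can be moved to any position in $[0.44N,0.441N]$ on its side without violating these assumptions.*

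We will cut the labels into cells of about $w=2\sqrt S$ labels and join consecutive cells by Lemma 3.2. In the proof, implied constants are absolute, $L=\lceil\varepsilon^{-1/4}\rceil$, and $q(j)=q(J)$ for $j<J$. Since $|S'|\le q+\frac12$, we have $w(j)=O(\varepsilon j)$ and $q$ is nondecreasing. Moreover, $w$ changes by $O(\varepsilon w)$ when $j$ changes by $O(w)$. A free label carries two *half-edges*, and a terminal carries one.

### 4.2 The middle

We use Skolem's partition [18] of $\{1,\dots,8s\}$ into pairs with differences $d=1,\dots,4s$. Its pairs are $6s\pm d/2$ for even $d$, then $(4s+1\pm d)/2$ for odd $3\le d\le2s-3$, then $(4s-1\pm d)/2$ for odd $2s+3\le d\le4s-3$, and finally $(s,s+1)$, $(2s,4s-1)$, $(s-1,3s)$, $(2s+1,6s)$.

Let $u=4s$ and $h=2u+1=(1+O(\sqrt\varepsilon))w(N)$, with $s$ chosen below. Let $\mu$ be a point near $N/2$, which from now on separates the two sides. Form $M+1$ *final cells*, with $M$ as in Lemma 3.3. The last is $(\mu-h,\mu]$, the one before it is $(\mu,\mu+h]$, the one before that is $(\mu-2h,\mu-h]$, and so on. Two consecutive final cells have centers at some distance $th$, and the edges between them will have lengths $th-u,\dots,th+u$.

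On the first $2u$ labels of the last cell, draw the Skolem pairs whose differences are free lengths. Their number $u'$ is even by (S1). The other $h-2u'=O(q)$ labels $b$ of that cell are *exceptional*. Join each by an *exceptional edge* to its own free label $b'\in[\mu+2Mh,\mu+3Mh]$, using distinct lengths. Each $b'$ then has one half-edge left.

Let $j^*$ be the number of lengths above $Mh+u$ that are still free. Choose $\mu$ so that exactly $j^*$ half-edges lie to the right of the final cells. Parity allows this: The original number of free lengths has the parity of the number of terminals on the right, and $M$ and $u'$ are even. Counting all half-edges shows that $j^*-h$ of them lie to the left of the final cells. Also $\mu=N/2+O(h)$.

Let $x(j)$ and $y(j)$ be the positions of the $j$th half-edges on the left and on the right. Let $c(j)$ be the $j$th free level, and put $D(j)=\sum_{i\le j}(c(i)-x(i)-y(i))$. For $J/2\le j\le j^*$,
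$$x(j),\,y(j)=j/2+O(q),\qquad c(j)=j+O(q),\qquad D(j)=S(j)+O(\varepsilon w^2).\tag{2}$$
To see the last estimate, note that up to $O(q^2)$,
$$D(j)=\sum_i(j/2-x(i))_++\sum_i(j/2-y(i))_+-\sum_i(j-c(i))_+ .$$
Without marks, the right side is $j/2+O(1)$. Each mark adds its term in $S$, and the exceptional edges add $O(qw)$.

We now arrange that
$$D(j^*)=(h^2-1)/4.\tag{3}$$
Let $\Delta(s)$ be the left side minus the right side. It equals the sum of the levels of the originally free lengths above $u$, minus the sum of the positions of the original half-edges not used by Skolem pairs. Indeed, the exceptional edges and the edges between final cells contribute zero to this difference.

When $s$ increases by $1$, the point $\mu$ and each exceptional label move by $O(1)$, so $\Delta$ changes by $O(h)$. By (2), $\Delta$ changes sign in the allowed range of $s$. So, with the leaf of (S4) in the middle of its range, some $s$ has $\Delta(s)=O(\varepsilon N)$. Moving the leaf one step changes $\Delta$ by $1$, and this gives (3).

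### 4.3 Cells and rounds

We choose cuts $0=j_0=j_1<j_2<\cdots$ and put $h_i=j_{i+1}-j_i$. *Cell* $i$ consists of the labels carrying the half-edges numbered $j_{i-1}+1,\dots,j_{i+1}$, on the left for odd $i$ and on the right for even $i$. *Round* $i$ will join cell $i$ to cell $i+1$ by $h_i$ edges, using the free levels numbered $j_i+1,\dots,j_{i+1}$.

Before the first mark we take $h_{2t-1}=h_{2t}=2t$, and the rounds are explicit. Cell $2t-1$ has positions $(t-1)^2,\dots,t^2-1$, and cell $2t$ has positions $t^2-t,\dots,t^2+t-1$. Round $2t-1$ joins position $x$ to $x+2t-1$ if $x\le t^2-t$, and to $x$ if $x\ge t^2-t$. Round $2t$ joins $y$ to $y+2t+1$ if $y<t^2$, and to $y$ otherwise. Together these two rounds use each level in $[2t^2-2t,\,2t^2+2t)$ once.

Keep these cells up to an even index $g$ with $J-40\sqrt J\le j_g\le J-20\sqrt J$, and put $g'=g+50$. Choose the later cuts so that

- no label is split between two cells, and $h_i=(1+O(\sqrt\varepsilon))w(j_i)$;
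- $h_i\ge h_{i-1}+2q$ for $g<i\le g'$;
- the final cells are cells $f,\dots,f+M$, so that $j_f=j^*$ and $h_i=h$ for $i\ge f-1$.

This is possible because there are $\Omega(1/\varepsilon)$ rounds after $g'$, and a discrepancy $O(h)$ can be spread over $\varepsilon^{-1/2}$ of them.

### 4.4 Assigning vertices to cells

We give each thread $P$ a walk through the cells. Let $i_P\ge g'$ be the first cell that is at least two beyond both terminals. Two straight *legs* lead from the terminals to cell $i_P$, and an even number of edges of $P$ remains. Each exceptional edge, together with a straight walk from $b'$ to the last cell, forms an *exceptional loop* with an even number of edges.

After the legs and exceptional loops are subtracted, round $i$ has $h_i'$ edges left. Counting half-edges shows that $h_i'$ is even. For each $t\ge1$, split $\{i:h_i'\ge2t\}$ into maximal intervals. Cut these further at every cell $i\in[g',f-1]$ with $i\equiv t\pmod L$ or $t\le2q(j_i)$. Each resulting interval is a *loop*, with two edges in each of its rounds.

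A loop is *initial* if it begins before cell $g'$; it then reaches that cell. A loop is *final* if it contains round $f-1$; it then contains all later rounds, and we add one Skolem edge to it. Every round $i\in[g',f-2]$ has at least $2q(j_i)$ *unit* loops, which consist of that round alone. Only $O(h_i/L)$ loops begin or end at a cell $i\ge g$.

We distribute the loops among the threads in three steps.

*(a)* Call $P$ good if it has at least $1000(f-i_P)+CL$ edges. Since $\sum_P(f-i_P)\le\sum_iq(j_i)=O(\varepsilon N)$, the good threads have at least $N/2$ edges. Give each good thread a unit loop in each of the rounds $i_P,\dots,f-2$. The final and exceptional loops have $O(L)$ edges each and $O(\varepsilon^{3/4}N)$ edges in all. Distribute them among the good threads, the final loops in pairs. We can do this so that no thread spends more than one percent of its edges in this step.

*(b)* The initial loops have $O(\sqrt J)$ edges each and at most $1.05J$ edges in all. By (S3), the threads with $i_P=g'$ have at least $1.2J$ edges. There are $O(\varepsilon\sqrt J)$ such threads, so a greedy packing of the initial loops into them wastes only $O(\varepsilon J)$ edges and succeeds.

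*(c)* Take the rounds $i=g',\dots,f-2$ in order. Call $P$ active if $i_P\le i$ and it has edges left. Give each active thread a unit loop of round $i$, unless it has one. Then give the other loops beginning in round $i$ to active threads. If a thread has too few edges left for a loop, cut the loop; the rest is a loop that begins later.

Apart from step (a), at most $j_i+O(Lw)\le1.01j_i$ edges have been handed out by round $i$. So by (S3) there is always an active thread when one is needed. The totals agree, so at the end every thread is used up.

The loops of each thread form a connected multigraph with even degrees, attached to cell $i_P$. Treat each exceptional edge and the two edges after $b'$ as a single edge. Traverse the multigraph by an Euler tour, between the two legs.

Call a visit of a walk to a cell a *source* if both its edges lead forward, and a *sink* if both lead back. At the last cell, Skolem edges and exceptional edges count as leading forward. Reversing the part of a walk between a source and a sink in the same cell turns both into ordinary visits. Conversely, two ordinary visits in the same direction can be turned into a source and a sink.

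First remove sources and sinks in pairs for as long as possible. Then cells $i\le g$ have no sinks, and have one source for odd $i$ and none for even $i$. The final cells have neither, and every other cell has $O(h_i/L)$ of each. Next create pairs until each cell with $g<i<f$ has at least $h_i/L$ sources. The numbers of sources and sinks in such a cell differ by $O(\sqrt\varepsilon h_i)$. No sink is adjacent to a terminal or to a label $b'$.

### 4.5 Assigning labels

Rounds $i<g-1$ are the explicit ones. Now consider a round with $g-1\le i<f$. The *offset* of a label is its position minus that of the center of its cell. Sources will have offsets of absolute value at most $0.4h_i$.

First label greedily the following vertices of cell $i+1$, using levels of round $i$: its sinks, the neighbors of sources of cell $i$, and those neighbors of sinks of cell $i+2$ that are not sources. Give sinks offsets of absolute value at most $h_i/100$, and the others at most $h_i/10$. There are $O(h_i/L)$ such vertices, and by (2) each has $\Omega(h_i)$ choices. Indeed, both neighbors of a sink have offsets at most $0.4h_i$ in absolute value, and any other vertex has one earlier neighbor and can take an offset of the opposite sign.

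Suppose that cell $i+1$ is on the right; the other case is symmetric. The edges of round $i$ have the correct sum of levels exactly when the positions of their ends in cell $i+1$ sum to
$$D(j_{i+1})+\sum_{j_i<j\le j_{i+1}}y(j).$$
By (2), $D(j_{i+1})=h_i^2/4+O(\sqrt\varepsilon h_i^2)$. So the offsets of these ends must have a prescribed sum of size $O(\sqrt\varepsilon h_i^2)$.

These ends are the free labels of the cell, with sinks counted twice and sources omitted. The condition therefore prescribes the sum of the offsets of the sources, and its absolute value is at most $h_i/50$ times their number. We label the sources accordingly. In round $g-1$ the condition holds by the explicit formulas, and in round $f-1$ it is (3).

The remaining ends in cell $i$, labels in cell $i+1$, and levels now satisfy Lemma 3.2, after centering and negating the levels. That lemma completes the round.

Finally, we must route the $h$ vertices of cell $f$ to the last cell, so that vertices joined by a Skolem edge arrive at a Skolem pair, and the others arrive at their exceptional labels. Exchanging the ends of one pair if necessary, we may assume that the required permutation is even. Lemma 3.3 supplies the last $M$ rounds. This proves Lemma 4.1. ∎

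## 5. Few supports: proof of Theorem 1.1

Consider a sequence of trees with $k/m\to0$. We may assume that either $\ell=o(m)$ or $\ell\ge cm$.

### 5.1 Few leaves

Let $\ell=o(m)$ and $N=n$. The threads are the maximal paths of vertices of degree two that have at least 200 edges. Contract each thread to a node, weighted by its number of edges, and give all other nodes weight zero. The resulting tree $T_1$ has $\Theta(\ell)$ nodes. Its average weight tends to infinity, and it has no path of more than 200 nodes of degree two.

Walk around $T_1$, sharing the weight of each node equally among its visits. Start where the partial sums of the weights, with their average subtracted, are smallest. Then every initial part of the walk has at least the average weight per visit. Root $T_1$ at the start and order its nodes by first visit. For each $s$, the first $s$ nodes form a subtree of weight at least $\omega s$, where $\omega\to\infty$.

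Fix a large absolute constant $R$, and let $U_i$ consist of the first $R^i$ nodes. Define $W_i$ by taking $W_{i-1}\cup U_i$ and adding one further child for each node that has a child outside this set. Then $|W_i|\le3R^i$, and the paths of nodes of degree two in $W_i$ have bounded size. So if $R^i\le|T_1|$, then $W_i$ has $\Omega(R^i)$ childless nodes outside $W_{i-1}$.

A node of $W_i\setminus W_{i-1}$ has *phase* $i$, or phase $i+1$ if it is childless in $W_i$. Phases do not decrease away from the root, and $\Omega(R^i)$ edges lead from a phase at most $i$ to phase $i+1$.

Let $K$ and $t$ be large parameters. Put the two color classes of $T$ on opposite sides. Label the nodes of phase $i$ greedily at positions $t+KR^i+O(R^i)$, giving the two terminals of a thread adjacent positions. One leaf is instead placed as in (S4).

Put $x=j-2t$ and $X=\min(x,K\ell)$. The marks of level at most $j$ come from phases with $R^i=O(1+X/K)$. So replacing each position by its nominal value $t+KR^i$ changes $S(j)$ by $O(1+X^2/K^2)$. With nominal positions,
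$$S(j)=\frac j2-(j-2t-2K)_++\sum\big[(j-a-b)_+-(j-2b)_+\big],$$
where the sum is over the edges of $T_1$, from a parent at position $a$ to a child at position $b\ge a$. Each bracket is nonnegative, and it equals $b-a$ once $j\ge2b$. The edges between phases therefore give, for large $K$,
$$S(j)\ge t-x/2+cX^2/K-CK,\qquad q(j)=O\big(1+\min(\ell,(x+\sqrt S)/K)\big).$$

If $\ell\ge c_0\sqrt n$ for a constant $c_0>0$, choose a constant $K$ large in terms of $c_0$ and $\varepsilon$, and then a large constant $t$. Then $S\ge t/2+cX^2/(2K)$, which gives (S2). Condition (S3) holds because $U_i$ has weight at least $\omega R^i$, unless it is all of $T_1$.

If $\ell=o(\sqrt n)$, take $t=\lfloor3n/8\rfloor$. Then $S\ge n/5$ and $q=O(\ell)$, and all terminals have level $J+o(\sqrt n)$. Again (S2) and (S3) hold.

In both cases (S1) and (S4) are clear, so Lemma 4.1 applies.

### 5.2 Laying out stars

When there are many leaves, we give most of them the largest labels. In this subsection, positions and levels refer to the whole interval $\{0,\dots,n\}$, except that any label may be regarded as left or right.

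Let $\omega\to\infty$ and $k'\le m/\omega^2$. Let $2=p_1<\dots<p_{k'+1}$ be labels congruent to $2$ modulo $10$, with $p_i\le Ci$. Divide the right positions $2,\dots,Y-1$ into consecutive *runs* $1,\dots,k'$, each with at least $\omega$ positions. The *slot* of a position $y$ in run $i$ is the level $y+p_i$.

The slots increase with $y$. After run $i$ they skip $p_{i+1}-p_i$ levels, which we call *gap levels*. We use vertices of degree two to cover these.

**Lemma 5.1 (Runs).** *There is a union $F$ of disjoint paths, each with at most eight edges and $O(k')$ edges in all, with the following properties. Its edges join left labels to right positions below $Y$, called helpers, and every helper has degree two. Together with the edges from $p_i$ to the other positions of run $i$, it uses each level below $Y+p_{k'+1}$ exactly once. Its left labels are at most $m/100$ and are not congruent to $2$ modulo $10$. For every $x$, at most $2x/\sqrt\omega$ of them lie in $[p_{k'+1},p_{k'+1}+x]$.*

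*Proof.* Make the right positions $0$ and $1$ helpers, joining $0$ to the labels $0,3$ and joining $1$ to the labels $0,1$. This uses levels $0,\dots,3$.

A *demand* is a level that still needs an edge of $F$. At first the demands are the gap levels. Let $c_1>c_2$ be the two largest demands, and put $\Lambda=\min(c_2/4,m/1000)$. We choose a position $y$ whose slot lies in $[c_2-\Lambda,c_2-\Lambda/2]$, and take one of two steps.

- If there is a third demand in $[c_2-3\Lambda,c_2)$, make $y$ a helper and join it to the labels $c_1-y$ and $c_2-y$. Its slot becomes a new demand.
- Otherwise, the levels in $[c_2-3\Lambda,c_2)$ lie in one run $i$. Make $y$ and $y+1$ helpers. Join $y$ to $p_i+1$ and $c_1-y$, and join $y+1$ to $p_i-1$ and $c_2-y-1$. Each of the two helpers covers the slot of the other, so no new demand arises.

After a step of the second kind, the remaining demands are complete gaps preceding run $i$. So each run is used for at most one such step, and we never have exactly one demand. By induction $c_1\le4c_2$ and $c_1-c_2\le3m/1000$. There are $O(k')$ steps.

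Let $H(t)$ count the steps so far with $c_2\le t$. These steps meet at least $2H(t)-1$ demands that are at most $t$. Each of those is a gap level or comes from a step with $c_2\le4t/3$. Hence
$$2H(t)\le1+Ct/\omega+H(4t/3).$$
Downward induction from $t\ge m/1000$ gives $H(t)\le C't/\omega+1$. In particular, $c_2=\Omega(\omega)$ in every step.

We require the two labels involving $c_1$ and $c_2$ to avoid the residues $1,2,3$ modulo $10$. We also require them to be at distance at least $\sqrt\omega$ from $p_{k'+1}$ and from all such labels of earlier steps. The first requirement leaves four tenths of the choices of $y$. By the bound on $H$, the second requirement and the helpers already chosen exclude only $o(\Lambda)$ choices. So $y$ can always be found, and all the stated properties follow. The only left labels used twice are $0$, $1$ and $3$. ∎

### 5.3 Many leaves

Let $\ell\ge cm$, and let $\omega\to\infty$ so slowly that $k\omega^{10}\le m$. A *hub* is a support with at least $2\omega$ leaves; let there be $k'$ of them. The other supports have $o(m)$ leaves in all.

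Label the closure of the hubs by Lemma 2.1 with $a=2$. Let $p_1,\dots,p_{k'}$ be the labels of the hubs, and choose $p_{k'+1}=O(k')$ beyond all labels used. For a large constant $K$, keep back $\lfloor m/(100K)\rfloor$ leaves, at most half of the leaves at each hub. The numbers of the other leaves at the hubs are the sizes of the runs.

Apply Lemma 5.1 and put the leaves of each hub on its run; each helper displaces one leaf. All but $O(k)$ internal vertices have degree two and are not supports, and they form $O(k)$ paths. From these paths take well separated short subpaths to realize $F$. If the number of used lengths below $p_{k'+1}$ is odd, put one more edge on the labels $4$ and $5$. Put single vertices from these paths on all free labels below $p_{k'+1}$.

Let $I=[p_{k'+1},n-Y]$. All free labels lie in $I$, all free lengths are at most $N$, and $N=(1+1/(100K)+o(1))m$. From now on positions and levels refer to $I$. Fix a large constant $t$ and complete the preparation in three steps.

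1. Place one kept leaf as in (S4), and keep all its possible labels and lengths free. Order the other kept leaves by increasing distance of their hubs from $I$. Give the $i$th of them the length of level $2t+Ki$. Their labels are distinct and lie on the right, at positions at least $2t+Ki$.
2. From each remaining stretch of at least 300 unlabeled vertices of degree two, take a thread, omitting two vertices at each end. The $O(k)$ threads have $m-o(m)$ edges. Put the terminals of the $i$th longest thread at positions $t+(i-1)\omega+O(1)$, on the appropriate sides.
3. Label the remaining $o(m)$ vertices outside the threads greedily in $[0.1N,0.35N]$, using lengths of at least $N/20$. Each has at most two labeled neighbors, so this is possible.

Put $x=j-2t$ and $X=\min(x,m/100)$. The $i$th kept leaf contributes at least $\min((x-Ki)_+,Ki)$ to $S(j)$. The first two terminals contribute at least $-x$. Apart from these, the marks of level at most $j$ number $o(j)$, uniformly in $j$. Therefore, for large $K$ and then large $t$,
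$$S(j)\ge t/2+cX^2/K,\qquad q(j)=O\big(1+(X+\sqrt S)/K\big).$$
This gives (S2). The used lengths below $N/20$ are $O(k)=o(\sqrt{S(N)})$, which gives (S1). The $i$ longest threads have $\Omega(i\omega^{10})$ edges, which gives (S3). Lemma 4.1 applies, and Theorem 1.1 is proved. ∎

## 6. Many supports: proof of Theorem 1.2

Consider a sequence of trees with $k\ge\delta n$. For an internal vertex $v$, let $\deg^\circ v$ be the number of its internal neighbors. Put
$$\nu_d=\lim\frac1n\sum_{\deg^\circ v\ge d}\deg^\circ v .$$
After passing to a subsequence, these limits exist and we are in one of three cases.

- **Case I.** Some vertex $v$ has $\deg^\circ v\ge c_0n$, for a constant $c_0>0$.
- **Case II.** We have $\max\deg^\circ=o(n)$, and $\nu_d\ge d^{-10}$ for infinitely many $d$.
- **Case III.** We have $\max\deg^\circ=o(n)$, and $\nu_d<d^{-10}$ for all large $d$.

A *twig* consists of an internal vertex, its *head*, and all its descendants. It hangs at the parent of its head. In Case I, at least $c_0n/2$ twigs with at most $4/c_0$ vertices hang at $v$.

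### 6.1 The longest edges

The largest lengths can be realized in very few ways, so we use them first. The components of the unlabeled forest are called *pieces*.

**Lemma 6.1 (Preparation).** *For every small $\gamma>0$ there are positive constants $\beta\le\gamma$, $\varepsilon\le\gamma\beta/\log(1/\beta)$ and $K$ such that, for large $n$, there are a partial labeling and an interval $I$, shifted to $\{0,\dots,N\}$, with the following properties.*

- **(P1)** *Every label is within $\gamma N$ of $I$, and all lengths above $N$ are used.*
- **(P2)** *Call the labels of absolute value at most $\varepsilon N/10$ the zone. Apart from the zone and the lengths up to $\varepsilon N/5$, at most $\varepsilon N/K$ labels in $I$ and lengths up to $N$ are used.*
- **(P3)** *Each piece has at most $K$ vertices and at most two edges to labeled vertices. At most $\gamma\varepsilon N$ pieces have two such edges, and these leave distinct vertices of the piece. A piece is regular if its labeled neighbors are in the zone. The other pieces have at most $\gamma N$ vertices in all.*
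- **(P4)** *There are $\beta N$ labeled vertices, the spares, outside $I$ and at distance at least $\beta N$ from it. Each is the only labeled neighbor of some piece.*
- **(P5)** *Either some piece contains a vertex of even degree, or the original labels of the vertices of even degree have an even sum.*

*In Case I the interval is not shifted, $v$ has label $0$, and all but $\gamma n$ of the twigs mentioned above are pieces.*

*Proof.* Positions and levels refer at first to $\{0,\dots,n\}$.

*Cases I and II.* In Case I, the only *hub* is $v$. Choose $\lceil4\beta n\rceil$ of its small twigs, with $\beta$ small, and then choose $\varepsilon$.

In Case II, take a large $d$ with $\nu_d\ge d^{-10}$. Call a twig small if it has at most $d^{12}$ vertices. The heads of the other twigs form a subtree with at most $n/d^{12}$ childless vertices. It follows that at least $d^{-11}n$ small twigs hang at vertices that have at least $d/2$ of them.

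Choose such vertices as hubs, in order of increasing depth, each with all its small twigs. Skip vertices inside chosen twigs, and stop when $d^{-30}n$ twigs have been chosen. There are $O(d^{-31}n)$ hubs, and the chosen twigs have $O(d^{-18}n)$ vertices. Put $\beta=d^{-30}/4$ and $\varepsilon=d^{-61/2}$.

In both cases, label the closure of the hubs by Lemma 2.1 with $a=0$. Give the heads of the chosen twigs the right positions $0,1,2,\dots$, taking the hubs in increasing order of their labels. When we pass to a hub with label $p$, some levels are skipped, at most $p$ in all so far. Since $d$ is large, at least $20p$ heads have already been placed.

Cover each skipped level by an edge from an unused head among the last $10p$ to one of its children. The child gets a left label of at most $11p$. At least $7p$ choices give a free label that is not a multiple of $10$.

Let $I$ run from the label of the last hub to just below the last head. All left labels used lie in the zone. The unused heads in the first half are the spares.

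*Case III.* Put $\gamma'=\gamma\delta/100$ and $\beta=\delta\gamma'/20$. Choose $\varepsilon$, then $K$, and then a large $d$. We may assume that the supports having between $d$ and $d^{20}$ leaves have at most $\gamma n/10$ leaves in all.

Call a vertex *large* if it has $\deg^\circ\ge d$ or at least $d^{20}$ leaves. Delete the leaves of $T$ and the vertices with $\deg^\circ\ge d$. Cut each remaining component into subtrees, called *chunks*, with between $d^4$ and $d^5$ vertices, except for at most one smaller chunk per component.

A chunk is *usable* if it has at least $d^4$ vertices, no large vertex is within distance two of it, at least a fraction $\delta/4$ of its vertices are supports, and these have at most $4/\delta$ leaves on average. The first two conditions exclude $O(n/d^4)$ vertices. Each of the other two excludes at most $\delta(n+1)/4$ supports. So we can choose pairwise nonadjacent usable chunks with at least $\delta n/6$ vertices in all. Put $\eta=d^{-3}$.

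We claim that, for some constant $h$, any $h$ left positions $A$ and any $h$ right positions $B$ can be filled with chunks having at least $2h(1-\eta)$ edges of distinct levels. Split $A$ and $B$ into consecutive groups $A_i,B_i$ of size $w$, where $w$ and $h/w$ are large. Take chunks with about $2h(1-\eta/4)$ vertices in all. Each chunk picks a random pair of the form $(A_i,B_i)$ or $(A_{i+1},B_i)$, sends its two color classes to the two groups in random order, and picks independent uniform labels there. Discard outcomes with a repeated label or level.

Labels have load at most $1$, and each pair of labels is used as an edge with weight at most $1/w$. The allowed pairs with a given sum all have an end in one common group, so there are at most $w$ of them. Thus levels also have load at most $1$. The pair weights tend to $0$ as $w$ grows, and Fact 2.2 proves the claim.

To start, take a usable chunk for a much larger parameter $d'$, and stop using the chunks near it. The subtree spanned by its supports has either a very large degree or a long path through many supports and branch vertices. So it contains a star or a path in which $1000h$ vertices have a further edge, leading inside the chunk or to a leaf.

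Give this star or path the usual labeling of a caterpillar [16]. It uses the first $a$ left positions, the first $b$ right positions, and the levels $0,\dots,a+b-2$. Among the $1000h$ vertices, at least $250h$ are at least $250h$ positions behind the first free position of their side. Measure positions from $a$ and $b$ from now on, and levels from $a+b$.

*Block* $i$ takes the next $h$ free positions on each side and fills them as in the claim. Positions that it does not fill stay free. We then cover every missing level up to the sum of the two last positions of the block. For this we use a pendant edge from an earlier vertex to a free position beyond the block. We call that position a *hole*; later blocks skip it.

For $i\le100$ we use the $250h$ edges of the star or path. Their holes lie beyond the first 100 blocks. For $i>100$ we use leaves of supports in the first $i/100$ blocks.

Let $H(i)$ be the number of holes made by the first $i$ blocks. We show by induction that $H(i)\le10\eta hi$. Block $i$ ends before position $1.01ih$, and for $i>100$ its holes lie beyond $1.9ih$. The number of levels missing in a block is at most $2\eta h$ plus the number of holes it skips. Hence
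$$H(i)\le2\eta hi+H(0.6i)+200\eta h\le10\eta hi\qquad(i>100).$$
At least $\delta ih/1000$ supports are available, and only $O(H(i))$ of them are used or lead to an occupied position. So the process continues.

Stop after $\gamma'n/h$ blocks, and cover one more level in the same way. Let $I$ be the interval between the last blocks. The unused supports in the first half of the blocks are the spares.

Let $Q$ be the set of unlabeled internal neighbors of labeled vertices. Then $|Q|=O(n/d^4)$, and each member has at most $d$ labeled neighbors. Label $Q$ greedily in $[0.4N,0.6N]$. The holes, $Q$ and the new lengths number $O(n/d^3)$.

The leaves of the labeled chunks and of $Q$ number at most $\gamma n/3$. Also $Q$ has only $O(n/d^3)$ internal neighbors, so the larger pieces attached to it will have $O(Kn/d^3)$ vertices.

*Cutting.* In all cases, take $K$ large. The usual bottom-up procedure gives a set consisting of the root and at most $n/K$ other vertices, each with at least $K$ descendants, whose removal leaves components of at most $K$ vertices. Add the hubs, or $Q$ in Case III, and take the closure. Add every vertex with two neighbors in this closure, and call the resulting set $S$.

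Label the unlabeled members of $S$ greedily in $[0,\varepsilon N/10]$. The number of forbidden labels is $O(n/K+d^{-31}n)$ in Case II, $O(n/K)$ in Case I, and $O(n/K+d^2|Q|)$ in Case III. At most $|S|$ pieces have two labeled neighbors. This gives (P1)–(P4).

*Parity.* We give even original labels to all vertices labeled greedily, with at most one exception. Suppose that one of the eligible twigs or chunks contains a vertex $e$ of even degree. Then we do not use that twig or chunk, or anything inside it. If $e$ is later labeled greedily, we choose the parity of its label so that the sum in (P5) is even. If there is no such $e$, all labeled vertices of even degree have even labels. ∎

We now *flag* some leaves of regular pieces. In Cases II and III, flag one leaf at each support that lies in such a piece. In Case I, choose one leaf in each small twig at $v$ that is a piece. Flag either those whose support is the head or those whose support is not, whichever are more numerous. The first alternative is the *tied* case.

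There are at least $\delta'N$ flagged leaves, where $\delta'>0$ does not depend on $\gamma$. We choose $\rho$ small in terms of $\delta'$, and then $\gamma$ small in terms of $\rho$. Implied constants below do not depend on $\gamma,\beta,\varepsilon$ or $K$.

### 6.2 The template

Measure labels from $\lfloor N/2\rfloor$, and let $r=\lfloor3N/16\rfloor$. A triple $(p,-x,d)$ stands for a leaf with label $x$ at a support with label $p$, joined by an edge of length $|d|$. We use $\sigma_1(z)$ and $\sigma_2(z)$ for $|z|\le2r$, and $\sigma_3(z)$ for $|z|<N$.

A spoke *occupies* the labels $p$ and $x$ and the length $|d|$. In the tied case it also occupies the length of the edge from $p$ to $v$. Exclude the $O(1)$ spokes that have a zero entry or in which two occupied elements coincide.

Each label or length is occupied by at most 20 spokes; let it pick one of them at random. Select a spoke if all its elements pick it and a further coin succeeds, so that the probability is exactly $\rho$. Spokes occupying disjoint elements are selected independently. The label $p$ of a selected spoke is a *seat*.

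Lemma 3.1 applies to the selected spokes with $|z|\le2r$. In the tied case we must check that the extra length of one spoke in a move is not identically the length of another. In merging, all entries are too small for this. In shrinking, it happens only when the entry being replaced is the label of $v$, which is never free.

### 6.3 A fractional labeling

Use $N/16$ as the unit, so that labels lie in $[-8,8]$ and lengths in $[0,16]$. The *root* of a regular piece is its top vertex; the parent of the root is in the zone, near $-8$.

The *standard* placement puts the root and all vertices at even distance from it at $x$, and the other vertices at $-x$. The edge above the root has length $8+x$, and the other edges have length $2|x|$. If $x$ is uniform, every label and every length is uniform. We ignore for now the second edges of pieces to labeled vertices.

We modify this placement so that flagged leaves follow the selected spokes, while all loads stay uniform. Write $U[a,b]$ and $V[a,b]$ for the uniform probability measures on an interval of labels and of lengths.

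The spokes $\sigma_3$ agree with the standard placement. Moving leaves to the spokes $\sigma_1$ changes labels by $U[-3,3]-U[-6,6]$ and lengths by $V[0,3]-V[0,12]$. Moving an equal mass to the spokes $\sigma_2$ changes labels by the opposite amount and lengths by $V[0,3]-V[0,6]$. So we need a correction that leaves the labels unchanged and changes the lengths by a multiple of
$$Z=V[0,6]+V[0,12]-2V[0,3].$$

Consider the pieces that contain flagged leaves. Let a fraction $\theta\le\frac12$ of their vertices be roots, and let a fraction $a$ be at even distance from the root. Write $V_i=V[4i-4,4i]$. Combine three changes.

- Add $U[4,8]-U[0,4]$ to the distribution of their roots. Per vertex, lengths change by $\frac{1-\theta}2(V_3+V_4-V_1-V_2)+\theta(V_4-V_3)$.
- Move flagged leaves from $[4,8]$ to $[0,4]$ with mass $a$, and from $[-8,-4]$ to $[-4,0]$ with mass $1-a$, by translation. This restores the labels and changes lengths by $\frac12(V_2-V_4)$.
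- Let flagged supports in $[2,4]$ and in $[6,8]$ exchange their leaves, by translation, with mass $\theta/2$. Lengths change by $\frac\theta2(2V_3-V_2-V_4)$.

The total change is $\frac{1-\theta}2(V_3-V_1)$, in the lengths only.

Now let $E_i=V[i-1,i]$ and $E_0=E_1$. If flagged supports in $[\frac{i-2}2,\frac{i-1}2]$ exchange leaves with those one unit to the right, lengths change by $2E_i-E_{i-1}-E_{i+1}$. For $1\le i\le11$, these vectors generate as a cone all $\sum_{j\le12}z_jE_j$ with $\sum z_j=0$ and $\sum_j(j-i)_+z_j\le0$ for every $i$.

For $V_3-V_1$, all eleven of these sums are positive. Hence $Z-C(V_3-V_1)$ lies in the cone for a large absolute constant $C$, and the correction exists.

All these changes have density $O(\rho)$, while flagged supports have density at least $\delta'/2$ everywhere. So they can be realized by letting each flagged support choose independently, with probabilities depending on its label, between taking a seat, shifting its leaf, and keeping the standard placement. All probabilities and loads are constant between consecutive multiples of $N/32$, which we call *grid points*.

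### 6.4 Rounding

If (P5) provides a piece with a vertex of even degree, withhold that piece from this subsection and do not use its spare.

Group the regular pieces into classes, according to their parent in the zone and according to whether they are single leaves. Pass to a subsequence and withhold pieces with at most $\gamma N$ vertices in all. We may then assume that boundedly many classes have $\Theta(N)$ pieces and that all others have $o(N)$. In Cases II and III, the large classes consist of single leaves. We may also assume that the retained pieces have $(1-\alpha)N$ vertices, where $0\le\alpha=O(\gamma)$. Scale their weights by $1/(1-\alpha)$, so that the total load is $1$.

In a large class, the label of a root determines the length above it. We therefore reserve the two together, using the minimum-hash device of [3]. Let $p_1,p_2,\dots$ be the labels of the parents of the large classes, measured from the left end of $I$.

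Balls in the group generated by the $p_i$ grow polynomially. So some ball $F$ of bounded size satisfies $|F\triangle(F+p_i)|\le\rho|F|$ for all $i$. Give every integer two independent uniform variables in $[0,1]$. Let $\chi(z)$ be the first variable at the point of $z+F$ where the second is smallest. Then $\chi(z)=\chi(z-p_i)$ with probability at least $1-\rho$.

In each grid cell, choose disjoint intervals $J_i\subset[0,1]$. Let $z$ be a label at distance at least $\varepsilon N/2$ from the grid points, again measured from the left end. Give it the role *root of class $i$*, and reserve the length $z-p_i$, if $\chi(z)=\chi(z-p_i)\in J_i$, neither element is occupied by a selected spoke, and an independent coin succeeds. No length is reserved twice.

The roots have total load at most $1-\Omega(\delta')$, and $\rho$ is small. So we can choose the intervals and coins to make the probability of each root role equal to its load. In the tied case, roots on seats are not counted in this load, since their spokes reserve their lengths. Labels and lengths that have no other role are *plain*. Each is plain with probability $\Omega(\delta')$.

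A pattern consists of a piece, the labels of its vertices with their roles, and its plain lengths. Leaves given by spokes and reserved lengths are omitted. Weight the patterns as in Section 6.3, with the following adjustments.

1. Add independent uniform integer offsets in $[-\sqrt N,\sqrt N]$ to the labels, and discard outcomes with a repeated label or length.
2. For each piece, remove a central interval of $O(\gamma N)$ root positions, so that its total weight is $1$.
3. Remove the root positions within $\varepsilon N$ of a grid point, and multiply all weights by $1-\varepsilon$.
4. Include the length of the second edge to a labeled vertex, if there is one, and delete the patterns that contain a used label or length.

By step 3, the patterns avoid the zone and the shortest lengths, and the length above a root stays in its intended grid cell. The second edges add load $O(\gamma\varepsilon)$, which the factor $1-\varepsilon$ absorbs. By (P2), the deletions in step 4 remove total load $O(\varepsilon N)$. The offsets and the bound $o(N)$ on the other classes make all pair weights $o(1)$.

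Apply Lemma 2.3, and label the pieces that it selects. Call a selected spoke *live* if its seat has been filled and its leaf label and its length were free. Attach the flagged leaves according to the live spokes.

Step 2 affects only central seats and roots, plain labels, and lengths below $0.53N$. So whp we obtain a partial labeling with the following properties.

- There are $O(\gamma N)$ unlabeled vertices, and $O(\gamma N)$ selected spokes are not live.
- Only $O(\varepsilon N)$ of these spokes have seats outside the central interval.
- Only $O(\varepsilon N)$ free lengths exceed $0.53N$.

### 6.5 Finishing

To *take* a live spoke is to unlabel its leaf, which frees one label and one length. We call such a leaf *loose*, as we do a flagged leaf at a seat whose spoke was not live.

Each operation below takes at most three spokes $\sigma_3$, depending on one parameter. For all but $O(1)$ values of the parameter they occupy disjoint elements. So, as in Lemma 3.1, whp each operation has many disjoint selected versions. There are $\Omega(\rho\beta N)$ of them in the first step and $\Omega(\rho^3N)$ in the others.

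*Long lengths.* Suppose that the length $N-j>0.53N$ is free. Choose an unused spare, at distance $g$ from $I$, such that the label at distance $j+g$ from the opposite end of $I$ is the leaf of a live spoke $\sigma_3$. Take that spoke, and give its leaf label to the neighbor of the spare. This uses the length $N-j$ and frees the length $N-2(j+g)+O(1)$.

Since $g\ge\beta N$, after $O(\log(1/\beta))$ repetitions the freed length is below $0.53N$. In all we use $O(\varepsilon N\log(1/\beta))=O(\gamma\beta N)$ spares and spokes, and none of these spokes is central. So a choice is always available.

*Other vertices.* Label greedily all unlabeled vertices that are not loose leaves. Each has at most two labeled neighbors. Give it a label $x$ with $|x|\le N/100$, taking one spoke to obtain $x$ and one spoke for each of the required lengths. These lengths are below $0.53N$.

If there are two labeled neighbors, one of them was labeled in this step by (P3). We can therefore keep their labels at least three apart, which makes the spokes for the two lengths disjoint. In the tied case, one of the two spokes with leaf label $x$ avoids a coincidence of its extra length with the required lengths. We can also prescribe the parity of $x$. By (P5), we can thus ensure that the original labels of the vertices of even degree have an even sum.

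If the central label is free, take spokes $\sigma_3(2p)$ and $\sigma_3(p)$ with $p$ near $N/10$, and move the leaf of the first to the center.

*Signs.* Now only $O(\gamma N)$ loose leaves are unlabeled. Let $W$ consist of the labels of their supports, the negatives of the free labels, and the free lengths, in the three coordinates. These entries are nonzero and have absolute value at most $3r$, and there are equally many in each coordinate.

Complete the vertex labeling $\phi$ arbitrarily, and use that each length has the parity of the sum of its two ends. This shows that the sum of $W$ is congruent modulo $2$ to
$$\binom{n+1}2+\sum_v\deg(v)\phi(v)\equiv\sum_v(\deg v-1)\phi(v)\equiv0 .$$

Taking a spoke $\sigma_3(z)$ and entering its length in $W$ with the opposite sign changes the sum by $2z$. With $O(\gamma N)$ such steps we bring the sum into $[-N/2,-N/10]$. Two more steps, with $z+z'$ prescribed, make it zero.

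Lemma 3.1 now partitions $W$ and the live spokes with $|z|\le2r$ into triples. Each triple attaches one leaf to a support, and every remaining label and length is used once. This proves Theorem 1.2. ∎

In Case I the vertex $v$ has kept the label $0$. We use this for spiders.

*Proof of Corollary 1.4.* By Theorem 1.1 we may assume that $k>\delta_0m$. Suppose that $m$ is large, and delete the legs with one edge. The remaining spider has at most $2m$ edges and falls under Case I, so it has a graceful labeling with the center at $0$. Give the deleted leaves the next labels.

Suppose instead that $m$ is bounded. Label the center $0$, and give the $j$th vertex of the $i$th longer leg the label $(2i+1)2^{m+1-j}$. These labels are distinct, and each equals the length of the edge leading to it. For large $n$, the legs with one edge take all remaining labels. ∎

## 7. Concluding remarks

We have proved the graceful tree conjecture for all large trees whose internal vertices form a fixed positive fraction of the tree, and for all trees with $k\le\delta_0m$. Any infinite sequence of counterexamples must therefore have $m=o(n)$ and $k>\delta_0m$.

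The following questions remain open here.

1. Are the remaining large trees graceful? In them, the absorbing structure of Section 6 is much smaller than the number of leaves. Lemma 5.1 lays out arbitrarily many leaves exactly, but it needs more vertices of degree two than such a tree may have.
2. How large must $n$ be in Theorem 1.3? Our proof passes to subsequences and gives no explicit bound.
3. How are the labelings counted in [12] distributed among the trees? In particular, what is the exponential order of the number of graceful labelings of a typical tree, relative to $n!$?
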